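\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Prob}{{\mathbb P}}
\newcommand{\Bk}{{\mathcal B}}
\newcommand{\Dk}{{\mathcal D}}
\newcommand{\Lk}{{\mathcal L}}
\newcommand{\Dsc}{{\mathscr D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}

\begin{document}

\title[Self-similar measures with nowhere dense support]
{Absolutely continuous self-similar measures with nowhere dense support}
\author{Claude}
\date{Autonomous unpublished manuscript}


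\begin{abstract}
We give an explicit self-similar Cantor set in $\R$ of positive Lebesgue measure. This answers the one-dimensional case of a question of Peres and Solomyak. The set supports a self-similar measure with a density in $L^2$, and for every finite $q$ there is such an example with a density in $L^q$. We also show that two contraction ratios suffice for a nowhere dense attractor of positive measure. For systems with rational translations whose ratios are reciprocals of integers from a given semigroup, such attractors exist if and only if the semigroup is non-lacunary. Finally, in $\R^d$ for $d\ge 3$ we construct exponentially separated systems, with one contraction ratio and a dense group of rotations, whose self-similar measure is absolutely continuous, has power Fourier decay, and has nowhere dense support.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

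Let $\Phi=\{f_j\}$ be an iterated function system (IFS) consisting of finitely many contracting similitudes of $\R^d$. Its \emph{attractor}, or \emph{self-similar set}, is the non-empty compact set $K=\bigcup_j f_j(K)$. Positive weights $p_j$ with sum one determine the \emph{self-similar measure}
$$
\mu=\sum_j p_j\,(\mu\circ f_j^{-1}),
$$
a probability measure whose support is $K$. We write $\wh\mu(\xi)=\int e^{-2\pi i\langle \xi,x\rangle}\,d\mu(x)$, and $\mu\in\Dsc_d$ if $\mu$ has \emph{power Fourier decay}, that is, $|\wh\mu(\xi)|=O(|\xi|^{-\gamma})$ for some $\gamma>0$. Lebesgue measure of a set $F$ is denoted by $|F|$. The IFS is \emph{homogeneous} if all its maps have the same linear part. It has \emph{exact overlaps} if two different words in the maps $f_j$ have the same composition.

When $\mu$ is absolutely continuous, $|K|>0$. This paper is concerned with the next question: must $K$ then contain a ball?

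\subsection{Historical background}
Absolute continuity of overlapping self-similar measures has mostly been established for typical parameters. For Bernoulli convolutions this was done by Erd\H{o}s \cite{Erd} near the contraction ratio $1$, and by Solomyak \cite{Sol95} in the whole range $(\frac12,1)$. Shmerkin \cite{Shm14} obtained a much smaller exceptional set by combining power Fourier decay with the dimension theory of Hochman \cite{Hoch14}. His method was adapted to non-homogeneous systems on the line \cite{SSS} and in the plane \cite{SoSp}. Solomyak \cite{Sol25}, using work of Corso and Shmerkin \cite{CoSh}, carried it to homogeneous systems in $\R^d$, $d\ge3$. One consequence in \cite{Sol25} is that the fat Sierpi\'nski tetrahedron has positive volume for typical super-critical ratios. Results for specific systems include those of Lindenstrauss and Varj\'u \cite{LV} and of Kittle and Kogler \cite{KK24,KKp}. On the line, the dimension of every self-similar measure is now determined by the solution of the exact overlaps conjecture \cite{OAI,KKeo}.

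Positive measure is known to force an interior point in two situations: when the similarity dimension equals $d$, by Schief \cite{Schief}, and under the weak separation property, by Zerner \cite{Zerner}. Peres and Solomyak \cite{PS} asked whether a self-similar set can have positive Lebesgue measure and empty interior. Cs\"ornyei, Jordan, Pollicott, Preiss and Solomyak \cite{CJPPS} found such sets in the plane. Their systems consist of homotheties, and the construction depends on an invariant family of parallel lines, some of which meet the attractor in small sets. There is no counterpart of this in $\R$, and as far as we know the question on the line has remained open.

Two random versions of the one-dimensional problem have opposite answers. Dekking, Simon, Sz\'ekely and Szekeres \cite{DSSS} showed that randomly perturbed self-similar sets of similarity dimension greater than one contain intervals. Orgov\'anyi and Simon \cite{OS} obtained sets of positive measure without interior by deleting cylinders at random. For sufficient conditions under which typical self-affine sets have interior, see \cite{FF}.

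\subsection{Statement of new results}
Our main result settles the question on the line.

\begin{theorem}\label{th:line}
{\rm (i)} For each positive divisor $b$ of $30$ and each integer $j$ with $b\le j<210b$, let
$$
f_{b,j}(x)=\frac{x+j}{210\,b},\qquad
p_{b,j}=\frac1{840\,b}\,\sin^2\Bigl(\frac{\pi\lfloor j/b\rfloor}{210}\Bigr).
$$
The corresponding self-similar measure is absolutely continuous, with a density in $L^2(\R)$. The attractor $K\subset[0,1]$ is nowhere dense, and $|K|\ge\frac12$.

{\rm (ii)} For every $q<\infty$ and $\eps>0$ there is a self-similar measure on $[0,1]$ with nowhere dense support and with a density $\rho$ satisfying $\|\rho-1\|_{L^q[0,1]}<\eps$.
\end{theorem}

The other two theorems concern the following family of systems. Let $Q=[0,1]^d$. For an expanding similitude $E$ given by an integer matrix, put
$$
\Dk(E)=\{j\in\Z^d:\ E^{-1}(Q+j)\subset {\rm int}\,Q\},
$$
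and let
$$
\Phi(E_1,\dots,E_k)=\{x\mapsto E_i^{-1}(x+j):\ 1\le i\le k,\ j\in\Dk(E_i)\}.
$$
On the line this amounts to taking the digit systems in bases $E_1,\dots,E_k$ together, and removing the first and the last digit from each. We regard a Gaussian integer as a similitude of $\R^2\cong\C$. Recall that non-zero numbers $a,b$ are \emph{multiplicatively independent} if $a^sb^t\neq1$ for all $(s,t)\in\Z^2\setminus\{0\}$.

\begin{theorem}\label{th:two}
Let $a,b$ be multiplicatively independent positive integers $(d=1)$ or Gaussian integers $(d=2)$, both divisible by some integer $N\ge2$, with $|a|\le|b|$. For all sufficiently large $r$, the attractor $K_r$ of $\Phi(a^r,b^r)$ is nowhere dense and satisfies
$$
|K_r|\ge 1-C|a|^{-r},\qquad C=C(a,b).
$$
\end{theorem}

For instance, the two ratios $2^{-r}$ and $6^{-r}$ are enough on the line. The choice $a,b=4\pm2i$ gives planar examples with a single contraction ratio and a dense group of rotations.

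In dimensions three and higher, exact overlaps can be avoided as well.

\begin{theorem}\label{th:high}
Let $d\ge3$ and $q<\infty$. There is a self-similar IFS in $\R^d$ with rational coefficients and a common contraction ratio such that:
\begin{enumerate}
\item[{\rm (i)}] the rotation parts generate a dense subgroup of $SO(d)$;
\item[{\rm (ii)}] there are no exact overlaps, and the similarity dimension exceeds $d$;
\item[{\rm (iii)}] the self-similar measure with equal weights has a density in $L^q(\R^d)$ and belongs to $\Dsc_d$;
\item[{\rm (iv)}] the attractor is nowhere dense.
\end{enumerate}
\end{theorem}

An IFS with rational coefficients and no exact overlaps is exponentially separated in the sense of \cite{HochRd}. Thus exponential separation, irreducibility, super-criticality and power Fourier decay, taken together, do not imply that the attractor has an interior point.

All three constructions use one mechanism. A point $x$ lies in $K$ when it has an infinite orbit in $Q$ under the inverse maps. Modulo $\Z^d$, such an orbit is determined by a path in the semigroup generated by the expanding matrices. For $x$ in a dense set of rational points, every path is led to the lattice and is stopped there. For a typical $x$ the obstacles are scattered over the semigroup, and if the semigroup is large enough, some path passes between them.

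\begin{remark}
(a) Several tools are borrowed from other subjects. The estimate in Theorem~\ref{th:line} is modelled on the second moment criterion for directed polymers in $3+1$ dimensions, due to Imbrie and Spencer \cite{IS} and Bolthausen \cite{Bolt}. Here the environment is deterministic, and divisibility of frequencies takes the place of independence. The multi-scale decomposition in Theorem~\ref{th:two} follows G\'acs \cite{Gacs} and Durand, Romashchenko and Shen \cite{DRS}. The rotations in Theorem~\ref{th:high} are controlled by reduction modulo a prime, as in the construction of free rotation groups by \'Swierczkowski \cite{Sw}.

(b) Our examples on the line are non-homogeneous and have exact overlaps. We do not know whether either feature can be removed, or whether the density in Theorem~\ref{th:line} can be made bounded.
\end{remark}

\subsection{Application: which contraction ratios occur}
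Following Furstenberg \cite{Fur}, a multiplicative semigroup of integers is called \emph{non-lacunary} if it contains two multiplicatively independent elements.

\begin{corollary}\label{cor:semigroup}
Let $\Sigma\subset\{2,3,\dots\}$ be a multiplicative semigroup. There is an IFS of maps $x\mapsto x/n+t$, with $n\in\Sigma$ and $t\in\Q$, whose attractor has positive measure and empty interior, if and only if $\Sigma$ is non-lacunary.
\end{corollary}

\begin{proof}
If $m,n\in\Sigma$ are independent, apply Theorem~\ref{th:two} with $a=mn$ and $b=m^2n$.

Otherwise, the ratios of any such IFS have the form $N^{-n_i}$ for a single integer $N\ge 2$. This case falls under \cite{Zerner}, but a direct argument is short. After a dilation we may assume that the translations are integers. Then for each $x\in K$ there is $i$ with $N^{n_i}x\in K+\Z$. Hence, with $n=\max n_i$, the closed set
$$
X=\bigcup_{0\le r<n}N^rK \pmod 1
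$$
satisfies $NX\subset X$. If $|K|>0$, ergodicity of multiplication by $N$ shows that $X$ is the whole circle. By Baire's theorem, $K$ has an interior point.
\end{proof}

\subsection{Application: chains of multiples}
Write $\|x\|_{\R/\Z}$ for the distance to the nearest integer. For any fixed increasing sequence of integers $n_k$, the sequence $n_kx$ is dense modulo one for a.e.\ $x$. The situation changes when there is a choice between two factors at each step.

\begin{corollary}
For Lebesgue-a.e.\ $x\in\R$ there is a sequence $1=n_0<n_1<\cdots$ with $n_{k+1}/n_k\in\{2,3\}$ and $\inf_k\|n_kx\|_{\R/\Z}>0$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{th:two} with $a=6$, $b=12$. Almost every $x\in[0,1]$ belongs to some $K_r$, which is a compact subset of $(0,1)$. This gives a sequence with quotients in $\{6^r,12^r\}$ for which all $n_kx$ lie in $K_r+\Z$. Split each step into multiplications by $2$ and $3$. The infimum decreases at most by the factor $12^r$, because $\|mx\|_{\R/\Z}\le m\|x\|_{\R/\Z}$.
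\end{proof}

\section{Preliminary steps of the proofs}

All the systems considered below consist of maps
\begin{equation}\label{eq:maps}
f_{E,j}(x)=E^{-1}(x+j),\qquad j\in\Z^d,
\end{equation}
where $E$ is an expanding integer similitude and $f_{E,j}(Q)\subset Q$. In particular, $K\subset Q$. The following lemma provides the gaps in all cases.

\begin{lemma}\label{lem:gaps}
Suppose that all entries of all the matrices $E$ in the IFS are divisible by an integer $N\ge2$. Suppose also that one of the following holds:
\begin{enumerate}
\item[{\rm (a)}] $K\subset{\rm int}\,Q$;
\item[{\rm (b)}] $d=1$, all $E$ are positive, and $K\subset[\delta,1]$ for some $\delta>0$.
\end{enumerate}
Then $K$ is nowhere dense.
\end{lemma}

\begin{proof}
If $x=f_{E,j}(y)$, then $Ex=y+j$. By induction, for every $x\in K$ and every $n$ there is a product $G$ of $n$ of the matrices such that $Gx\in K+\Z^d$. Every such product maps $N^{-n}\Z^d$ into $\Z^d$.

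In case (a), $K+\Z^d$ contains no lattice point, so $K$ misses the dense set $\bigcup_nN^{-n}\Z^d$. In case (b), let $M$ be the largest of the numbers $E$. If $x=mN^{-n}+t$ with $m\in\Z$ and $0<t<\delta M^{-n}$, then $Gx\in\Z+(0,\delta)$ for every product $G$ of length $n$. Hence $x\notin K$, and these points $x$ are dense. Since $K$ is closed, the lemma follows.
\end{proof}

We identify functions on $Q$ with functions on $\T^d=\R^d/\Z^d$, and norms are taken on $\T^d$. The \emph{spectrum} of a function is the set of $m\in\Z^d$ for which its Fourier coefficient is non-zero. For a non-singular integer matrix $E$ let
$$
U_Eh(x)=h(Ex).
$$
This is an isometry of every $L^q(\T^d)$, and it maps the spectrum of $h$ by the transpose $E^t$.

Given weights $p_{E,j}$, the operation $\nu\mapsto\sum p_{E,j}\,(\nu\circ f_{E,j}^{-1})$ acts on densities on $Q$ by
\begin{equation}\label{eq:L}
\Lk h=\sum_{E,j}p_{E,j}\,|\det E|\,\mathbf 1_{f_{E,j}(Q)}\,U_Eh .
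\end{equation}
The operator $\Lk$ preserves integrals. We put $\rho_n=\Lk^n1$. The measures $\rho_n\,dx$ converge weakly to $\mu$, so weak compactness of balls in $L^q$ gives the next statement.

\begin{lemma}[Reduction]\label{lem:red}
Let $1<q<\infty$ and $c\in\R$. If $\|\rho_n-c\|_q\le C$ for all $n$, then $\mu$ has a density $\rho$ with $\|\rho-c\|_q\le C$.
\end{lemma}

\section{Proof of Theorem~\ref{th:line}}

We treat both parts together and assume, as we may, that $q\ge2$. Fix $r\ge1$, let $N=210^r$, and define a function on $\T$ by
$$
g(x)=\begin{cases}-\cos\bigl(2\pi\lfloor210x\rfloor/210\bigr),&\text{if }\{210x\}<210/N,\\ 0,&\text{otherwise,}\end{cases}
$$
where $\{\cdot\}$ is the fractional part. It has the following properties.
\begin{enumerate}
\item[(g1)] The function $g$ is constant on each interval $[i/N,(i+1)/N)$, and $|g|\le1$. On $[0,1)$ we have $g(x)=-1$ exactly when $x<1/N$.
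\item[(g2)] The spectrum of $g$ is contained in $\pm1+210\Z$. In particular, $\int g=0$.
\item[(g3)] $\|g\|_q^q\le 210/N$. If $r=1$, then $\|g\|_2^2=\frac12$.
\end{enumerate}
For (g2), note that $e^{2\pi i\lfloor210x\rfloor/210}$ is the product of $e^{2\pi ix}$ and a function of period $1/210$, and that the cut-off also has period $1/210$.

Consider the maps and weights
$$
f_{b,j}(x)=\frac{x+j}{Nb},\qquad p_{b,j}=\frac{1+g(j/(Nb))}{8Nb},\qquad b\mid30,\quad 0\le j<Nb.
$$
Since $30$ has eight divisors and $\int g=0$, the weights add up to one. They vanish exactly when $j<b$, and we discard those maps. For $r=1$ we obtain the system in part (i). The attractor lies in $[1/N,1]$, so it is nowhere dense by Lemma~\ref{lem:gaps}(b). By (g1), formula \eqref{eq:L} becomes
\begin{equation}\label{eq:LP}
\Lk h=(1+g)\,Ph,\qquad\text{where}\quad P=\frac18\sum_{b\mid30}U_{Nb}.
\end{equation}
It remains to bound the functions $\rho_n$. We use two lemmas.

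Let $\pi_m$ be the distribution of $N^mb_1\cdots b_m$, where the $b_i$ are independent uniformly chosen divisors of $30$. Then $P^m=\sum_s\pi_m(s)U_s$.

\begin{lemma}\label{lem:coll}
The distributions $\pi_m$ have pairwise disjoint supports, and the numbers $c_m=\sum_s\pi_m(s)^2$ satisfy $\sum_{m\ge1}c_m<\frac12$.
\end{lemma}

\begin{proof}
The exponent of $7$ in $N^mb_1\cdots b_m$ equals $rm$, which gives the first claim. The exponents of $2$, $3$ and $5$ in $b_1\cdots b_m$ are independent binomial variables with parameters $(m,\frac12)$. Therefore
$$
c_m=\Bigl(4^{-m}\binom{2m}m\Bigr)^3\le(\pi m)^{-3/2},
$$
and $\zeta(3/2)\,\pi^{-3/2}<0.47$.
\end{proof}

We recall the following consequence of Burkholder's square function inequality \cite{Burk} and Minkowski's inequality. For $2\le q<\infty$ there is a constant $C_q$ such that every finite sequence of martingale differences $d_i\in L^q$ satisfies
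\begin{equation}\label{eq:burk}
\Bigl\|\sum_i d_i\Bigr\|_q\le C_q\Bigl(\sum_i\|d_i\|_q^2\Bigr)^{1/2}.
\end{equation}

\begin{lemma}\label{lem:orth}
Let $s$ range over a finite set of positive integers with no prime factors other than $2,3,5,7$. Suppose that the spectrum of each $h_s\in L^q(\T)$ consists of integers coprime to $210$. Then the functions $U_sh_s$ are orthogonal to each other and to the constants, and
$$
\Bigl\|\sum_sU_sh_s\Bigr\|_q\le C_q^4\Bigl(\sum_s\|h_s\|_q^2\Bigr)^{1/2}.
$$
\end{lemma}

\begin{proof}
Every frequency of $U_sh_s$ is non-zero and has the same exponents of $2,3,5,7$ as $s$. Hence the spectra are disjoint, which proves orthogonality.

Fix $p\in\{2,3,5,7\}$, and let $d_i$ be the sum of the terms for which $p^i$ exactly divides $s$. Conditional expectation onto the $\sigma$-algebra of sets of period $p^{-i}$ keeps precisely the frequencies divisible by $p^i$. So $d_i$ has period $p^{-i}$, and its conditional expectation onto sets of period $p^{-i-1}$ is zero. Read in decreasing order of $i$, the $d_i$ are martingale differences, and \eqref{eq:burk} applies. Use this for $p=2$, then inside each of the resulting groups for $p=3$, and then for $p=5$ and $p=7$. After four steps every group has at most one term.
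\end{proof}

\begin{proof}[Conclusion of the proof of Theorem~\ref{th:line}]
Put $u_n=P\rho_n$. By \eqref{eq:LP},
$$
u_0=1,\qquad \rho_{n+1}=(1+g)u_n,\qquad u_{n+1}=Pu_n+P(gu_n).
$$
Iterating the last identity, we obtain
\begin{equation}\label{eq:duh}
u_n=1+\sum_{m=1}^nP^m(gu_{n-m})=1+\sum_{m=1}^n\sum_s\pi_m(s)\,U_s(gu_{n-m}).
\end{equation}

Each $u_n$ has period $1/N$, and this has two consequences. First, by (g2), the spectrum of $gu_n$ is contained in $\pm1+210\Z$. Second, by (g1),
$$
\|gu_n\|_q=\|g\|_q\|u_n\|_q,\qquad \|\rho_{n+1}\|_q=\|1+g\|_q\|u_n\|_q .
$$
By Lemma~\ref{lem:coll}, each $s$ occurs in \eqref{eq:duh} for at most one $m$. Thus Lemma~\ref{lem:orth} applies to the double sum.

(i) Let $r=1$ and $q=2$. By orthogonality and (g3),
$$
\|u_n\|_2^2=1+\frac12\sum_{m=1}^nc_m\|u_{n-m}\|_2^2\le1+\frac14\max_{m<n}\|u_m\|_2^2 .
$$
By induction, $\|u_n\|_2^2\le\frac43$. Since $\|1+g\|_2^2=\frac32$, we get $\|\rho_n\|_2^2\le2$ for all $n$. By Lemma~\ref{lem:red}, $\mu$ has a density $\rho$ with $\|\rho\|_2^2\le2$. Finally,
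$$
1=\Bigl(\int_K\rho\Bigr)^2\le|K|\,\|\rho\|_2^2\le2|K|.
$$

(ii) Let $\kappa=C_q^4\|g\|_q$, where we take $C_q\ge1$. By (g3), $\kappa\to0$ as $r\to\infty$, and we may assume $\kappa\le\frac12$. From \eqref{eq:duh} and Lemmas~\ref{lem:coll} and~\ref{lem:orth},
$$
\|u_n-1\|_q\le\kappa\max_{m<n}\|u_m\|_q .
$$
By induction, $\|u_n\|_q\le2$ and $\|u_n-1\|_q\le2\kappa$. Hence
$$
\|\rho_{n+1}-1\|_q\le\|u_n-1\|_q+\|gu_n\|_q\le4\kappa .
$$
For large $r$ we have $4\kappa<\eps$, and Lemma~\ref{lem:red} completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{th:two}}

With only two ratios, the probability that two independent paths coincide at time $m$ is of order $m^{-1/2}$. This is not summable, so the method of the previous section is unavailable. Instead, we construct a single admissible path for most points $x$.

\subsection{Reduction}
Let $A=a^r$ and $B=b^r$, with $r$ large. The attractor $K_r$ is contained in ${\rm int}\,Q$, so it is nowhere dense by Lemma~\ref{lem:gaps}(a). We have to estimate its measure. We use $\Prob$ for Lebesgue measure on $x\in Q$.

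A \emph{site} is a pair of integers $z=(n,j)$ with $0\le j\le n$. Distances between sites are measured in the maximum norm. Let $Z\subset\T^d$ be the image of the set of points of $Q$ within distance $\sqrt d/|A|$ of $\partial Q$. Given $x$, call the site $(n,j)$ \emph{closed} if $A^{n-j}B^jx\in Z$, and \emph{open} otherwise. A \emph{path} is a sequence of sites $(n,j_n)$ with $j_0=0$ and $j_{n+1}-j_n\in\{0,1\}$.

\begin{lemma}\label{lem:path}
If there is an infinite path of open sites, then $x\in K_r$.
\end{lemma}

\begin{proof}
Suppose that $y\in Q$ has distance more than $\sqrt d/|A|$ from $\partial Q$, and let $E\in\{A,B\}$. Write $Ey=y'+j$ with $y'\in Q$ and $j\in\Z^d$. The cube $E^{-1}(Q+j)$ contains $y$ and has diameter at most $\sqrt d/|A|$, so $j\in\Dk(E)$. Thus $y$ is the image of $y'$ under a map of the IFS. Applying this along the path shows that $x$ belongs to a cylinder set of every level.
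\end{proof}

Let $\Lambda\ge 2$ be a large integer, to be chosen in terms of $a$ and $b$ only. Define scales
$$
\alpha_0=\Lambda,\qquad\beta_\ell=40\cdot2^\ell\alpha_\ell,\qquad\alpha_{\ell+1}=\Lambda\beta_\ell .
$$
Note that $\log\beta_\ell=O((\ell+1)^2)$. Let $\Bk_0=\Bk_0(x)$ be the set of closed sites, and set
$$
\Bk_{\ell+1}=\{z\in\Bk_\ell:\ \text{there is }z'\in\Bk_\ell\text{ with }\alpha_\ell<|z-z'|\le\beta_\ell\}.
$$
We say that $x$ is \emph{good} if, for every $\ell$, no site of $\Bk_\ell$ lies within distance $\beta_\ell$ of the origin. In view of Lemma~\ref{lem:path}, Theorem~\ref{th:two} follows from the next two propositions.

\begin{prop}\label{prop:det}
If $x$ is good, then there is an infinite path of open sites.
\end{prop}

\begin{prop}\label{prop:prob}
For a suitable $\Lambda$ and all large $r$, we have $\Prob(x\text{ is not good})\le C/|A|$, where $C=C(a,b)$.
\end{prop}

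\subsection{Proof of Proposition~\ref{prop:det}}
By compactness it suffices to find an open path of any given finite length $T$. Call a piecewise linear function $u:[0,T]\to\R$ \emph{$\ell$-admissible} if $u(0)=0$, its slope satisfies $|u'-\frac12|\le2^{-\ell-1}$, and
$$
|u(n)-j|>\alpha_\ell\quad\text{for all }(n,j)\in\Bk_\ell\text{ with }n\le T.
$$
If $u$ is $0$-admissible, then $j_n=\lfloor u(n)\rfloor$ defines an open path. If $\beta_\ell\ge T$, then $u(t)=t/2$ is $\ell$-admissible, because $x$ is good. It remains to pass from level $\ell+1$ to level $\ell$.

Let $u$ be $(\ell+1)$-admissible, and write $\alpha=\alpha_\ell$, $\beta=\beta_\ell$. Let
$$
D=\{(n,j)\in\Bk_\ell:\ n\le T,\ |u(n)-j|\le\alpha\}.
$$
Since $\alpha\le\alpha_{\ell+1}$, the set $D$ is disjoint from $\Bk_{\ell+1}$. We raise the graph of $u$ over the sites of $D$ by adding
$$
v(t)=\max\Bigl\{0,\ \max_{(n,j)\in D}\bigl(5\alpha-2^{-\ell-2}|t-n|\bigr)\Bigr\},
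$$
with $v=0$ if $D$ is empty. If $v(t)>0$, then $|t-n|<\beta/2$ for some $(n,j)\in D$. All sites of $D$ have $n>\beta$, so $v(0)=0$. The slope of $u+v$ differs from $\frac12$ by at most $2^{-\ell-1}$.

Suppose that a site $z'=(n',j')\in\Bk_\ell$ with $n'\le T$ satisfies
\begin{equation}\label{eq:hit}
|u(n')+v(n')-j'|\le\alpha .
\end{equation}
If $v(n')=0$, then $z'\in D$, which forces $v(n')=5\alpha$. So $v(n')>0$, and there is $z=(n,j)\in D$ with $|n-n'|<\beta/2$. As $u$ is $1$-Lipschitz and $v\le5\alpha$,
$$
|j-j'|\le|j-u(n)|+|n-n'|+|u(n')-j'|\le\alpha+\beta/2+6\alpha\le\beta .
$$
Since $z\notin\Bk_{\ell+1}$, it follows that $|z-z'|\le\alpha$. But then $v(n')\ge5\alpha-\alpha/4$, whereas
$$
j'-u(n')\le|j'-j|+|j-u(n)|+|n-n'|\le3\alpha .
$$
This contradicts \eqref{eq:hit}. Hence $u+v$ is $\ell$-admissible. \qed

\subsection{Decay of correlations}

\begin{lemma}\label{lem:corr}
If $\Lambda$ is large enough, then for all large $r$, all $\ell\ge0$, and all sites with $|z-z'|>\alpha_\ell$,
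$$
\Prob(z,z'\in\Bk_\ell)\le\Prob(z\in\Bk_\ell)\,\Prob(z'\in\Bk_\ell)+|A|^{-2^{\ell+1}}.
$$
\end{lemma}

\begin{proof}
For a measurable set $F\subset\T^d$ let $\omega(F)=\sup_{t\ne0}|F\,\triangle\,(F+t)|/|t|$. Averaging Parseval's identity for $\mathbf 1_F-\mathbf 1_{F+t}$ over $|t|\le1/M$, we obtain
\begin{equation}\label{eq:tail}
\sum_{|m|\ge M}|\wh{\mathbf 1_F}(m)|^2\le C_0\,\omega(F)/M
\end{equation}
with an absolute constant $C_0$. For a Boolean combination of sets, $\omega$ is at most the sum of its values on these sets. Taking the preimage under multiplication by $w$ increases $\omega$ at most by the factor $|w|$. Also, $\omega(Z)\le4$, since $Z$ is a union of $d\le2$ strips.

The event $\{z\in\Bk_\ell\}$ is determined by the states of the sites within distance
$$
R=\beta_0+\dots+\beta_{\ell-1}\le2\alpha_\ell/\Lambda
$$
of $z$, where $R=0$ if $\ell=0$. For $z=(n,j)$ put
$$
w_z=A^{\max(n-j-2R,\,0)}\,B^{\max(j-R,\,0)}.
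$$
Each of these sites corresponds to multiplication by $w_zA^sB^t$ with $0\le s\le4R$ and $0\le t\le2R$. Therefore the event has the form $\{w_zx\in F_z\}$, where, for $|B|\ge3$,
\begin{equation}\label{eq:omega}
\omega(F_z)\le4(2R+1)^2|B|^{6R}\le|B|^{8R+2}.
\end{equation}

If $|z-z'|>\alpha_\ell$, then $w_z/w_{z'}=A^sB^t$ with $\max(|s|,|t|)\ge\alpha_\ell/2-2R$. Write this quotient as $u/v$ in lowest terms, in $\Z$ or $\Z[i]$. Since $a$ and $b$ are multiplicatively independent, their vectors of prime exponents are linearly independent. Hence there is $c=c(a,b)>0$, independent of $r$, such that
$$
M:=\max(|u|,|v|)\ge|B|^{c\max(|s|,|t|)}\ge|B|^{c(\alpha_\ell/2-2R)}.
$$

By Parseval's identity, the covariance of the two events is a sum over the pairs of non-zero frequencies $m$ of $\mathbf 1_{F_z}$ and $m'$ of $\mathbf 1_{F_{z'}}$ with $\overline{w_z}\,m=\overline{w_{z'}}\,m'$. For such a pair, $\bar v$ divides $m$ and $\bar u$ divides $m'$. Thus either all the $m$ or all the $m'$ have modulus at least $M$. By the Cauchy--Schwarz inequality, \eqref{eq:tail} and \eqref{eq:omega}, the square of the covariance is at most
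$$
C_0\,|B|^{8R+2-c(\alpha_\ell/2-2R)}.
$$
We have $R\le2\alpha_\ell/\Lambda$ and $\alpha_\ell\ge2^\ell\Lambda$. So, for $\Lambda$ large in terms of $c$, this is at most $|B|^{-2^{\ell+2}}$ for every $\ell$.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Proposition~\ref{prop:prob}]
Let
$$
p_\ell=\max\Bigl\{\sup_z\Prob(z\in\Bk_\ell),\ |A|^{-2^\ell}\Bigr\}.
$$
Then $p_0\le6/|A|$. By the definition of $\Bk_{\ell+1}$ and Lemma~\ref{lem:corr},
$$
p_{\ell+1}\le(2\beta_\ell+1)^2\cdot2p_\ell^2\le18\beta_\ell^2\,p_\ell^2 .
$$
The series $\sum_\ell2^{-\ell}\log(18\beta_\ell^2)$ converges, so $p_\ell\le(C_1/|A|)^{2^\ell}$, with $C_1$ depending only on $\Lambda$. Similarly, $(\beta_\ell+1)^2\le C_2^{2^\ell}$. Therefore
$$
\Prob(x\text{ is not good})\le\sum_{\ell\ge0}(\beta_\ell+1)^2p_\ell\le\sum_{\ell\ge0}\bigl(C_1C_2/|A|\bigr)^{2^\ell}\le 2C_1C_2/|A|
$$
for large $r$. This proves the proposition, and with it Theorem~\ref{th:two}.
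\end{proof}

\section{Proof of Theorem~\ref{th:high}}

In this section the semigroup of linear parts is free. The averaging operator $P$ then has small norm on functions of mean zero, and no special choice of weights is needed.

\subsection{Construction of the rotations}

\begin{prop}\label{prop:rot}
Let $d\ge3$ and $k>2d$. There are $R_1,\dots,R_k\in SO(d)$ with rational entries such that:
\begin{enumerate}
\item[{\rm (a)}] distinct words of the same length in the $R_i$ have distinct products;
\item[{\rm (b)}] the $R_i$ generate a dense subgroup of $SO(d)$;
\item[{\rm (c)}] there are pairwise disjoint sets $Y_1,\dots,Y_k\subset\Q^d\setminus\{0\}$, invariant under multiplication by non-zero rationals, such that every $x\in\Q^d\setminus\{0\}$ satisfies $R_ix\in Y_i$ for all but at most $2d$ indices $i$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix a prime $p>2dk$ with $p\equiv1\pmod4$, and $\iota\in\F_p$ with $\iota^2=-1$. For $t\in\F_p$ let
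$$
y(t)=\sum_{l=1}^{d-2}t^{2l},\qquad a(t)=\bigl(1-y(t),\ \iota(1+y(t)),\ 2t,\ 2t^2,\ \dots,\ 2t^{d-2}\bigr)\in\F_p^d .
$$
For the standard bilinear form we have $\langle a(t),a(t)\rangle=0$. The first coordinate of $a(t)$ plus $\iota^{-1}$ times the second equals $2$, so the vectors $a(t)$ are non-zero and pairwise non-proportional. The coordinates of $a(t)$ are linearly independent polynomials of degree at most $2d-4$. Consequently,
\begin{equation}\label{eq:roots}
\text{a non-zero linear form on $\F_p^d$ vanishes at $a(t)$ for at most $2d-4$ values of $t$.}
\end{equation}

Let $J={\rm Diag}[-1,1,\dots,1]$, and note that $\langle Ja(t),a(t)\rangle=-2(1-y(t))^2$. Using \eqref{eq:roots} and $p>2dk$, choose distinct $t_1,\dots,t_k$ one after another so that
\begin{equation}\label{eq:trans}
\langle Ja(t_i),a(t_j)\rangle\ne0\quad\text{for all }i,j.
\end{equation}
Lift $a(t_i)$ to a vector $a_i\in\Z^d$. Then $p$ divides $|a_i|^2$. The first coordinate of $a_i$ is not divisible by $p$. So, after adding $p$ to it if necessary, we may assume that $p^2$ does not divide $|a_i|^2$. Define
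$$
R_i=\Bigl(I-\frac{2\,a_ia_i^t}{|a_i|^2}\Bigr)J .
$$
This is a product of two reflections, namely a rotation in the plane spanned by the first basis vector $e_1$ and $a_i$. The entries of $pR_i$ have denominators prime to $p$, and
\begin{equation}\label{eq:rank1}
pR_i\equiv c_i\,a_i(Ja_i)^t\pmod p,\qquad c_i\ne0\text{ in }\F_p .
\end{equation}

For $x\in\Q^d\setminus\{0\}$, let $[x]$ be the line in $\F_p^d$ obtained by reducing a primitive integer vector proportional to $x$. Put $Y_i=\{x:[x]=[a_i]\}$. By \eqref{eq:rank1}, we have $R_ix\in Y_i$ whenever the form $\langle Ja_i,\cdot\rangle$ does not vanish on $[x]$. Together with \eqref{eq:roots}, this proves (c).

By \eqref{eq:trans}, $R_iY_j\subset Y_i$ for all $i,j$. Thus $R_{i_1}\cdots R_{i_n}a_1\in Y_{i_1}$, so a product determines its first letter. Claim (a) follows by induction on the length.

Finally, \eqref{eq:trans} and \eqref{eq:rank1} give $(pR_i)^n\not\equiv0\pmod p$ for all $n\ge1$, so $R_i$ has infinite order. Hence the closure of the group generated by the $R_i$ contains all rotations of the plane spanned by $e_1$ and $a_i$. By \eqref{eq:roots}, the $a_i$ span $\R^d$. The Lie algebra of the closure therefore contains $e_1\wedge v$ for every $v\in\R^d$. These elements generate $\mathfrak{so}(d)$, which proves (b).
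\end{proof}

Let $N$ be a positive integer such that all the matrices $E_i=NR_i^t$ have even integer entries, and put $P=k^{-1}\sum_iU_{E_i}$.

\begin{lemma}\label{lem:gap}
Let $2\le q<\infty$ and $\eta=(1+\sqrt{2d})/\sqrt k$. If $h\in L^q(\T^d)$ has mean zero, then $\|Ph\|_q\le2\eta^{2/q}\|h\|_q$.
\end{lemma}

\begin{proof}
First let $h\in L^2$ have mean zero. Write $h=h_i'+h_i''$, where $h_i'$ contains the frequencies $m$ with $R_im\in Y_i$ and $h_i''$ contains the others. The spectrum of $U_{E_i}h_i'$ lies in $Y_i$, so these functions are orthogonal, and
$$
\Bigl\|k^{-1}\sum_iU_{E_i}h_i'\Bigr\|_2^2\le k^{-1}\|h\|_2^2 .
$$
Each frequency occurs in at most $2d$ of the functions $h_i''$, so
$$
\Bigl\|k^{-1}\sum_iU_{E_i}h_i''\Bigr\|_2^2\le k^{-1}\sum_i\|h_i''\|_2^2\le2d\,k^{-1}\|h\|_2^2 .
$$
Thus the operator $h\mapsto Ph-\int h$ has norm at most $\eta$ on $L^2$. Its norm on $L^\infty$ is at most $2$, and the lemma follows from the Riesz--Thorin theorem.
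\end{proof}

\subsection{Conclusion of the proof}
We may assume $q\ge2$. Fix $k>2d$ so large that $2\eta^{2/q}\le\frac18$. Then take $N$ as above and sufficiently large, and let $\Phi=\Phi(E_1,\dots,E_k)$, with equal weights. The linear parts of the maps are $N^{-1}R_i$. Claim (i) is Proposition~\ref{prop:rot}(b), and claim (iv) follows from Lemma~\ref{lem:gaps}(a).

Let $\Omega_i=\bigcup_{j\in\Dk(E_i)}E_i^{-1}(Q+j)$. The set $Q\setminus\Omega_i$ is covered by those cubes $E_i^{-1}(Q+j)$ which meet $\partial Q$, and there are $O_d(N^{d-1})$ of them. In particular,
$$
\#\Phi=kN^d\bigl(1-O_d(1/N)\bigr)>N^d
$$
for large $N$, so the similarity dimension exceeds $d$. If two words in $\Phi$ have the same composition, then they have the same length. By Proposition~\ref{prop:rot}(a), they have the same sequence of linear parts. For a fixed $i$, the images of ${\rm int}\,Q$ under the maps with different digits $j$ are disjoint, so the digits also agree, one after another. This proves (ii).

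Formula \eqref{eq:L} now reads
$$
\Lk h=\frac{kN^d}{\#\Phi}\Bigl(Ph-\frac1k\sum_i\mathbf 1_{Q\setminus\Omega_i}\,U_{E_i}h\Bigr).
$$
The integral of $|U_{E_i}h|^q$ over any cube $E_i^{-1}(Q+j)$ equals $N^{-d}\|h\|_q^q$. Hence
$$
\|\mathbf 1_{Q\setminus\Omega_i}\,U_{E_i}h\|_q\le O_d(N^{-1/q})\,\|h\|_q\le\tfrac18\|h\|_q
$$
for large $N$. We may also assume that $kN^d/\#\Phi\le2$. By Lemma~\ref{lem:gap},
$$
\|\Lk h\|_q\le\tfrac12\|h\|_q\qquad\text{whenever }\int h=0 .
$$
Since $\Lk$ preserves integrals and $\rho_{n+1}-\rho_n=\Lk^n(\rho_1-1)$, the functions $\rho_n$ converge in $L^q$ to a density $\rho$ of $\mu$, and $\|\rho-\rho_n\|_q=O(2^{-n})$.

It remains to prove the Fourier decay. The measure $\rho_n\,dx$ is an average of normalized Lebesgue measures on cubes of side $N^{-n}$. Its Fourier transform at $\xi\in\R^d$ is therefore $O_d(N^n/|\xi|)$, and
$$
|\wh\mu(\xi)|=O\bigl(N^n/|\xi|+2^{-n}\bigr)\qquad\text{for all }n.
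$$
Choosing $n$ with $(2N)^n\le|\xi|<(2N)^{n+1}$, we obtain $|\wh\mu(\xi)|=O(|\xi|^{-\gamma})$ with $\gamma=\log2/\log(2N)$. This proves (iii) and completes the proof of Theorem~\ref{th:high}. \qed

\end{document}
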